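\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}\newcommand{\codeg}{\operatorname{codeg}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\Vol}{\operatorname{Vol}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Cayley conjecture and disjunctions of lattice polytopes]{The Cayley Conjecture and the Spatial Dimension\\ of Disjunctions of Lattice Polytopes}
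\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52B20, 11H31, 90C10, 20K01}
\keywords{Cayley polytope, disjunctive hull, Ehrhart degree, integer decomposition property, residue group, covering radius}

\begin{abstract}
Let $P$ be a lattice polytope of dimension $d$ whose $h^*$-polynomial has degree $s$. We prove that if $d>2s$, then $P$ is a disjunctive hull (Cayley polytope). This settles the weak form of the Cayley conjecture, with the best possible threshold; the previous general threshold was quadratic in $s$. We also determine how small the constituents of the disjunction can be made. If $P$ has the integer decomposition property, or merely if its lattice points generate the lattice, they can be taken in dimension $2s$, as the strong form of the conjecture predicts. Otherwise dimension $2ps/(p-1)$ suffices, where $p$ is the least prime dividing the index of the sublattice they generate, and this constant is optimal for every $p$. Over all lattice polytopes the optimal bound is $4s-s^{2/3+o(1)}$. As consequences, every lattice polytope with an interior lattice point has covering radius at most $d/2$, the largest ratio of the normalized volume to the leading $h^*$-coefficient is $2^{2^{\Theta(s)}}$, and a disjunctive description of least dimension can be approximated within a factor of four in polynomial time.
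\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

\par\medskip\noindent\emph{Disjunctions and their spatial dimension.}
A choice among lattice polytopes $P_0,\ldots,P_n\subseteq\R^m$ is modeled by their \emph{disjunctive hull}~\cite{Balas}, or \emph{Cayley polytope},
\[
 \conv\textstyle\bigcup_{i=0}^n\bigl(P_i\times\{\mathbf e_i\}\bigr)\subseteq\R^{m+n},\qquad \mathbf e_0:=\mathbf 0 .
\]
The $P_i$ are the \emph{constituents}, and $m$ is the \emph{spatial dimension}. Qu and Lee~\cite{QL} start from such a description and ask how complicated the arithmetic of the hull can be. They find that three staircase simplices already produce every finite abelian group as the residue group of a simplex facet, and they relate the box points of these groups to failures of the integer decomposition property (IDP).

We study the converse question: which arithmetic conditions force a lattice polytope to be a disjunctive hull, with constituents of small dimension? For a $d$-dimensional lattice polytope $P$, let $m(P)$ be the least spatial dimension of a disjunctive hull unimodularly equivalent to $P$. One constituent is allowed, so $m(P)\le d$. We call $P$ a \emph{Cayley polytope} if $m(P)<d$; equivalently, $P$ has lattice width one.

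\par\medskip\noindent\emph{The degree and the Cayley conjecture.}
The \emph{codegree} $\codeg P$ is the least positive integer $t$ such that $tP$ has an interior lattice point, and the \emph{degree} is $s=\deg P:=d+1-\codeg P$. This is the degree of the $h^*$-polynomial of $P$; for a simplex it is the largest degree of a box point. Disjunctions have small degree, because $s\le m(P)$.

Batyrev and Nill~\cite{BN} asked whether, conversely, $m(P)$ is bounded in terms of $s$. Haase, Nill and Payne~\cite{HNP} proved that $m(P)\le(s^2+19s-4)/2$ for $s\ge1$, and to our knowledge no subquadratic bound has been found since. The \emph{Cayley conjecture} of Dickenstein and Nill~\cite{DN}, see also~\cite{DHNP}, has two forms:
\begin{itemize}
\item \emph{weak form:} if $d>2s$, then $P$ is a Cayley polytope;
\item \emph{strong form:} $m(P)\le2s$.
\end{itemize}
Higashitani~\cite{Hig} disproved the strong form. The weak form, and even the existence of a linear bound, remained open.

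\par\medskip\noindent\emph{Two examples.}
Write $\Sigma_n:=\conv\{\mathbf 0,\mathbf e_1,\ldots,\mathbf e_n\}$. The simplex $2\Sigma_{2s}$ has degree $s$, lattice width two, and IDP. So $2s$ cannot be lowered in either form, even under IDP.

The smallest of Higashitani's examples shows what goes wrong with the strong form. Let $a_1,\ldots,a_6$ be six of the seven nonzero vectors of $\F_2^3$. Consider $\Sigma_6$ in the lattice generated by $\Z^6$ and the points $\frac12(\langle a_i,g\rangle)_{i=1}^6$, $g\in\F_2^3$. A lattice point has at most four nonintegral coordinates, and four occurs, so the codegree is five and $s=2$. A coordinate sum $\sum_{i\in I}x_i$ is integral on the lattice exactly when $\sum_{i\in I}a_i=0$. Such nonempty sets $I$ exist, but no two are disjoint, because any two lines of the Fano plane meet. Hence $m=5>2s$ (Lemma~\ref{lem-simplex}). The simplex is a Cayley polytope, but its residue group $\F_2^3$ prevents a third constituent.

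\par\medskip\noindent\emph{Main results.}
Let $G_P$ be the quotient of $\Z^d$ by the differences of the lattice points of $P$. We call $P$ \emph{spanning} if $G_P$ is trivial. Every polytope with IDP is spanning.

\smallskip\noindent\emph{(A) The weak Cayley conjecture holds} (Theorem~\ref{thm-cayley}). Every lattice polytope of degree $s$ and dimension $d>2s$ is a Cayley polytope.

\smallskip\noindent\emph{(B) The strong form holds under IDP, and only $G_P$ obstructs it} (Theorems~\ref{thm-prime} and~\ref{thm-lower}). If $P$ is spanning, then $m(P)\le2s$. Otherwise
\[
 m(P)\le\frac{2p}{p-1}\,s,
\]
where $p$ is the least prime dividing $|G_P|$. The constant is optimal for every prime $p$. In particular, $s\le m(P)\le4s$ for every lattice polytope.

\smallskip\noindent\emph{(C) The optimal general bound} (Theorem~\ref{thm-optimal}). Let $f(s)$ be the maximum of $m(P)$ over all lattice polytopes of degree at most $s$. There are absolute constants $c,C>0$ such that, for all large $s$,
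\[
 4s-C\,s^{2/3}(\log s)^{1/3}\le f(s)\le4s-c\,s^{2/3}.
\]

\smallskip\noindent\emph{(D) Covering radius, volume and computation} (Section~\ref{sec-consequences}). A lattice $d$-polytope with an interior lattice point has covering radius at most $d/2$, the bound conjectured in~\cite{GMS,CSS}. The largest ratio of the normalized volume to the leading $h^*$-coefficient in degree $s$ is $2^{2^{\Theta(s)}}$. From the vertices of $P$ one can compute in polynomial time a disjunctive description of spatial dimension at most $4s\le4m(P)$.

\par\medskip\noindent\emph{Technique.}
The proofs measure how far $P$ must be dilated to capture a lattice point, and they split this cost into two parts. \emph{(i) Circuits.} If lattice points of $P$ form a circuit of dimension $k$, then averaging along their affine relation shows that the circuit has covering radius at most $k/2$. So we may project along it at a cost of one half per dimension, and repeat until a simplex remains. \emph{(ii) The residue group.} The coordinates of that simplex are characters of its residue group, and its disjunctive descriptions correspond to disjoint zero-sum sets of characters. If there is no zero-sum set, a product identity gives a residue with no integral coordinate, and this residue or its negative costs at most one half per dimension. Projecting along circuits translates the problem by half-lattice vectors, which preserves the symmetry under negation. This gives~(A). Averaging over the residue group gives the upper bounds in~(B), and averaging against a weight of low degree gives the one in~(C). The lower bounds come from random linear codes.

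\par\medskip\noindent\emph{Related work.}
Batyrev and Nill~\cite{BN} classified the polytopes of degree one. The Cayley conjecture was known for Gorenstein polytopes~\cite{HNP} and for smooth polytopes~\cite{DDP,DN}. Di Rocco, Haase, Nill and Paffenholz~\cite{DHNP} proved a version in which the codegree is replaced by a rational lower bound for it. For simplices, a linear bound follows from Nill's theorem~\cite{Nill} that a simplex of degree $s$ and dimension greater than $4s-2$ is a lattice pyramid. Higashitani's counterexamples~\cite{Hig} are the extremal simplices for that theorem. They come from binary simplex codes and have $m/s$ close to $8/3$; by~(C), no corrected form of the strong conjecture can have slope below four. For spanning polytopes see~\cite{HKN}.

Several of our tools are classical. Subadditivity of the covering radius under projection is in the spirit of Kannan and Lov\'asz~\cite{KL} and is used systematically by Codenotti, Santos and Schymura~\cite{CSS}, who proved the bound $d/2$ in~(D) for $d\le3$. The product identity for zero-sum-free sequences goes back to Olson~\cite{Olson} and to van Emde Boas and Kruyswijk~\cite{EBK}. Averaging over a residue group is Plotkin's argument from coding theory, our weight function is a variant of a Riesz product, and the random codes are of Gilbert--Varshamov type. The passage from a Cayley decomposition to a volume bound is the idea of~\cite{HNP}.

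\par\medskip\noindent\emph{Organization.}
Section~\ref{sec-prelim} fixes notation and describes simplices by their residue groups. Section~\ref{sec-circuits} reduces a polytope to a simplex. Sections~\ref{sec-cayley}, \ref{sec-prime} and~\ref{sec-optimal} prove (A), (B) and (C), and Section~\ref{sec-consequences} proves~(D).

\section{Preliminaries and basic bounds}\label{sec-prelim}
This section compares the degree with the spatial dimension and the covering radius, and then expresses the last two, for a simplex, in terms of its residue group.

\subsection{Disjunctive descriptions and the covering radius}
Unless stated otherwise, $P\subseteq\R^d$ is a $d$-dimensional polytope with vertices in $\Z^d$. We allow $d=0$; a point is its own interior. We write $\{u\}:=u-\lfloor u\rfloor$, and $\E$ denotes the mean over a finite group or coset. A \emph{lattice projection} is a linear map $\pi:\R^d\to\R^{d'}$ with $\pi(\Z^d)=\Z^{d'}$. Every rational subspace is the kernel of one.

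A \emph{disjunctive description} of $P$ with $n+1$ constituents is an affine map $\varphi:\R^d\to\R^n$ with integer coefficients and $\varphi(P)=\Sigma_n$. Such a map is surjective on lattices, and it sends vertices of $P$ to vertices of $\Sigma_n$. After a unimodular change of coordinates it is therefore a coordinate projection, and $P$ is the disjunctive hull of its fibers over these vertices. Thus $m(P)$ is the least value of $d-n$.

The \emph{covering radius} $\mu(P)$ is the least $t\ge0$ such that every real translate of $tP$ contains a lattice point. The minimum exists by compactness.

\begin{lemma}[Basic bounds]\label{lem-basic}
For every lattice polytope $P$,
\begin{equation}\label{eq-chain}
 d-\mu(P)\le\deg P\le m(P).
\end{equation}
If $\pi$ is a lattice projection with kernel of dimension $k$, then $m(P)\le k+m(\pi(P))$.
\end{lemma}
\begin{proof}
For $t>\mu(P)$, the interior of $tP$ contains a translate of $\mu(P)P$, hence a lattice point. So $\codeg P\le\lfloor\mu(P)\rfloor+1$, which is the first inequality. A description with $n+1$ constituents induces a map from the interior lattice points of $tP$ to those of $t\Sigma_n$. Hence $\codeg P\ge n+1$, which is the second. For the last assertion, compose $\pi$ with an optimal description of $\pi(P)$.
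\end{proof}

\subsection{Simplices and their residue groups}\label{sec-simplices}
Let $\Delta=\conv\{\mathbf 0,v_1,\ldots,v_n\}$ be an $n$-simplex with vertices in a lattice $\Lambda$ of rank $n$, and let $x_1,\ldots,x_n$ be the coordinates with respect to $v_1,\ldots,v_n$. The \emph{residue group} of $\Delta$ is the finite group $G:=\Lambda/\sum_i\Z v_i$. Each coordinate defines a character
\[
 \chi_i(g):=\exp\bigl(2\pi\sqrt{-1}\,x_i(g)\bigr)
\]
of $G$; let $q_i$ be its order. A nonempty set $I\subseteq[n]$ is \emph{zero-sum} if $\prod_{i\in I}\chi_i=1$, that is, if $x_I:=\sum_{i\in I}x_i$ takes integer values on $\Lambda$. In particular, $\{i\}$ is zero-sum exactly when $q_i=1$.

\begin{lemma}[Reading a simplex from its residue group]\label{lem-simplex}
In this notation:
\begin{enumerate}
\item $n-m(\Delta)$ is the largest number of pairwise disjoint zero-sum sets;
\item $\mu(\Delta)\le t$ if for every $\theta\in\R^n$ some $g\in G$ satisfies $\sum_i\{x_i(\theta+g)\}\le t$;
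\item if the restriction of $\chi_i$ to a subgroup $H\subseteq G$ has order $q$, then for every $\theta\in\R^n$ the mean of $\{x_i(\theta+g)\}$ over any coset of $H$ is less than $\frac12+\frac1{2q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Disjoint zero-sum sets $I_1,\ldots,I_j$ give the description $(x_{I_1},\ldots,x_{I_j})$, which maps $\Delta$ onto $\Sigma_j$. Conversely, a description onto $\Sigma_j$ can be composed with a symmetry of $\Sigma_j$ so that it fixes the origin. Its $l$th coordinate is then $x_{I_l}$, where $I_l$ indexes the vertices sent to $\mathbf e_l$.

(2) The point $\sum_i\{x_i(\theta+g)\}v_i$ lies in $t\Delta$ and in $\theta+\Lambda$. So $-\theta+t\Delta$ contains a lattice point.

(3) The values are $\alpha,\alpha+\frac1q,\ldots,\alpha+\frac{q-1}q$ for some $0\le\alpha<\frac1q$, each taken equally often.
\end{proof}

\section{From circuits to simplices}\label{sec-circuits}
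This section develops the reduction used in all the upper bounds. A \emph{circuit} is a minimal affinely dependent set of distinct lattice points. If it has $N\ge3$ points, its convex hull has dimension $N-2$, and its affine relation has no zero coefficient.

\begin{lemma}[Circuits cost one half per dimension]\label{lem-circuit}
Let $Q$ be the convex hull of a circuit, $k:=\dim Q$, $a$ a point of the circuit, and $V$ the linear span of $Q-a$. For every $x\in V$, the set $x+\frac k2(Q-a)$ contains a lattice point.
\end{lemma}
\begin{proof}
Translate so that $a=\mathbf 0$, and let the circuit be $a_1=\mathbf 0,a_2,\ldots,a_N$, with $N=k+2$. Choose nonzero integers $u_i$ with $\sum_iu_ia_i=\mathbf 0$ and $\sum_iu_i=0$. Fix $t>k/2$. Write $-x=\sum_iy_ia_i$, choosing the free coefficient $y_1$ so that $\sum_iy_i=t$. For $\tau\in[0,1]$ put
\[
 r_i(\tau):=\{y_i+\tau u_i\},\qquad R(\tau):=\sum_{i=1}^Nr_i(\tau).
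\]
Because $\sum_iu_i=0$, we have $R(\tau)\in t+\Z$ for every $\tau$. Because each $u_i$ is a nonzero integer,
\[
 \int_0^1R(\tau)\,d\tau=\frac N2=\frac k2+1<t+1 .
\]
Hence $R(\tau)\le t$ for some $\tau$. For this $\tau$, the point $w:=\sum_ir_i(\tau)a_i$ lies in $tQ$, since $\mathbf 0\in Q$. It differs from $\sum_i(y_i+\tau u_i)a_i=-x$ by a lattice vector. So $x+w$ is a lattice point of $x+tQ$. Letting $t$ decrease to $k/2$ proves the lemma, by compactness.
\end{proof}

\begin{lemma}[Lifting across a circuit]\label{lem-lift}
Let $Q\subseteq P$, $k$, $a$ and $V$ be as in Lemma~\ref{lem-circuit}, and let $\pi$ be a lattice projection with kernel $V$. Let $\theta\in\R^d$ and $t\ge0$. If
\[
 \pi\bigl(\theta+\tfrac k2a\bigr)+t\,\pi(P)
\]
contains a lattice point, then so does $\theta+(t+\frac k2)P$. For $t>0$ the same holds for interior lattice points.
\end{lemma}
\begin{proof}
Choose $y\in\theta+\frac k2a+tP$ above the given lattice point. If that point is interior, choose $y$ interior; this is possible because a linear surjection maps the interior of a convex body onto the interior of its image. The fiber $y+V$ contains a lattice point. By Lemma~\ref{lem-circuit}, so does $y+\frac k2(Q-a)$. This set lies in $\theta+tP+\frac k2Q\subseteq\theta+(t+\frac k2)P$, and it lies in the interior if $y$ is interior.
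\end{proof}

For a finite set $A\subseteq\Z^d$ with $\conv A=P$, let $G_A$ be the quotient of $\Z^d$ by the differences of points of $A$.

\begin{proposition}[Reduction to a simplex]\label{prop-reduce}
There is a lattice projection $\pi$, with kernel of some dimension $k$, such that $\pi(A)$ is the vertex set of a simplex $\Delta=\pi(P)$ and
\begin{equation}\label{eq-reduce}
 \mu(P)\le\tfrac k2+\mu(\Delta),\qquad m(P)\le k+m(\Delta).
\end{equation}
The residue group of $\Delta$ is a quotient of $G_A$.
\end{proposition}
\begin{proof}
As long as the current image of $A$, taken as a set, is affinely dependent, choose a circuit in it and project along that circuit. Each step lowers the dimension, so the process ends with an affinely independent set. By Lemma~\ref{lem-lift}, a step along a circuit of dimension $k'$ lowers the covering radius by at most $k'/2$. This gives the first inequality, and the second is Lemma~\ref{lem-basic}. Finally, $\pi$ is surjective on lattices and maps the differences of points of $A$ onto the differences of vertices of $\Delta$.
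\end{proof}

\section{The weak Cayley conjecture}\label{sec-cayley}
This section proves result~(A). The induction requires a statement about translates by half-lattice vectors, which we first prove for simplices.

\begin{lemma}[Simplices without a zero-sum set]\label{lem-zsf}
In the notation of Subsection~\ref{sec-simplices}, suppose that $m(\Delta)=n$, and let $\theta\in\frac12\Lambda$. Then some $y\in\Lambda-\theta$ satisfies
\[
 0<x_i(y)<1\quad(1\le i\le n),\qquad\sum_{i=1}^nx_i(y)\le\frac n2 .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem-simplex}(1) there is no zero-sum set. So the character $\prod_{i\in I}\chi_i$ has mean zero on $G$ for every nonempty $I$. Put $\zeta_i:=\exp(-2\pi\sqrt{-1}\,x_i(\theta))$. Expanding the product gives
\[
 \E_{g\in G}\prod_{i=1}^n\bigl(1-\zeta_i\chi_i(g)\bigr)=1 .
\]
Hence for some $g$ no factor vanishes. This means that some $y\in\Lambda-\theta$ has no integral coordinate. Adding integer multiples of the $v_i$, we may assume $0<x_i(y)<1$ for all $i$.

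Because $2\theta\in\Lambda$, the coset $\Lambda-\theta$ is closed under negation. So it also contains $y':=\sum_iv_i-y$, whose coordinates are $1-x_i(y)$. The coordinate sums of $y$ and $y'$ add up to $n$, so one of them is at most $n/2$.
\end{proof}

\begin{proposition}[Half-integral translates]\label{prop-half}
If $P$ is not a Cayley polytope, then for every $\theta\in\frac12\Z^d$ the polytope $\theta+\frac{d+1}2P$ has an interior lattice point.
\end{proposition}
\begin{proof}
We use induction on $d$; the case $d=0$ is trivial.

Suppose that $P$ is a simplex. Translating $P$ by a lattice vector changes $\theta$ by an element of $\frac12\Z^d$, so we may assume that $\mathbf 0$ is a vertex. The point $y$ of Lemma~\ref{lem-zsf} has positive coordinates with sum less than $(d+1)/2$. So $y$ is interior to $\frac{d+1}2P$, and $\theta+y$ is the required lattice point.

Otherwise the vertices of $P$ contain a circuit, of dimension $k\ge1$. Let $a$ be one of its points and $\pi$ the projection along it. Lemma~\ref{lem-basic} gives $d=m(P)\le k+m(\pi(P))$, so $\pi(P)$ is not a Cayley polytope. Also $\pi(\theta+\frac k2a)\in\frac12\Z^{d-k}$. By induction,
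\[
 \pi\bigl(\theta+\tfrac k2a\bigr)+\tfrac{d-k+1}2\,\pi(P)
\]
has an interior lattice point, and Lemma~\ref{lem-lift} completes the proof.
\end{proof}

\begin{theorem}[The weak Cayley conjecture]\label{thm-cayley}
A lattice polytope of degree $s$ and dimension $d>2s$ is a Cayley polytope. For every $s\ge1$ there is a lattice polytope of degree $s$ and dimension $2s$ that is not.
\end{theorem}
\begin{proof}
Suppose that $P$ is not a Cayley polytope. If $d$ is odd, Proposition~\ref{prop-half} with $\theta=\mathbf 0$ gives $\codeg P\le(d+1)/2$. If $d$ is even, take $\theta=v/2$ for a vertex $v$. Then $\theta+\frac{d+1}2P\subseteq\frac{d+2}2P$, so $\codeg P\le(d+2)/2$. In both cases $s=d+1-\codeg P\ge d/2$.

The simplex $2\Sigma_{2s}$ has lattice width two. Its $t$th dilate has an interior lattice point exactly when $2t\ge2s+1$, so its degree is $s$.
\end{proof}

\section{The strong form and the least prime of the index}\label{sec-prime}
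This section proves result~(B). Subsection~\ref{sec-upper} bounds the spatial dimension in terms of the covering radius, which by~\eqref{eq-chain} is stronger than a bound in terms of the degree. Subsection~\ref{sec-lower} shows that the constants are optimal.

\subsection{Upper bounds}\label{sec-upper}
\begin{theorem}[Spatial dimension versus degree]\label{thm-prime}
Let $P$ have degree $s$. If $P$ is spanning, and in particular if $P$ has IDP, then
\[
 m(P)\le2\bigl(d-\mu(P)\bigr)\le2s .
\]
Otherwise, with $p$ the least prime dividing $|G_P|$,
\[
 m(P)\le\frac{2p}{p-1}\bigl(d-\mu(P)\bigr)\le\frac{2p}{p-1}\,s\le4s .
\]
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop-reduce} with $A=P\cap\Z^d$. Translate a vertex of $\Delta$ to the origin, put $n=d-k$, and let $n_1$ be the number of indices with $q_i>1$. The other indices are zero-sum singletons, so Lemma~\ref{lem-simplex}(1) and~\eqref{eq-reduce} give
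\begin{equation}\label{eq-m}
 m(P)\le k+n_1 .
\end{equation}
By Lemma~\ref{lem-simplex}(2) and~(3) with $H=G$, we have $\mu(\Delta)\le\sum_i(\frac12+\frac1{2q_i})$. With~\eqref{eq-reduce}, this gives
\begin{equation}\label{eq-defect}
 d-\mu(P)\ge\frac k2+\sum_{i=1}^n\frac{q_i-1}{2q_i}.
\end{equation}
Every $q_i$ divides $|G_P|$, because $G$ is a quotient of $G_P$. If $P$ is spanning, then $n_1=0$, and $d-\mu(P)\ge k/2\ge m(P)/2$. Otherwise $q_i>1$ implies $q_i\ge p$, so the right side of~\eqref{eq-defect} is at least $\frac{p-1}{2p}(k+n_1)$. The bounds in terms of $s$ follow from~\eqref{eq-chain}.

Finally, under IDP every lattice point of $tP$ is a sum of $t$ lattice points of $P$. For large $t$ the differences of the lattice points of $tP$ generate $\Z^d$, so $P$ is spanning.
\end{proof}

\subsection{Simplices from random codes}\label{sec-lower}
The spanning bound is attained by $2\Sigma_{2s}$. For the other bounds we need residue groups in which every nonzero residue behaves like the average, and in which all zero-sum sets are large.

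\begin{theorem}[Optimality for every prime]\label{thm-lower}
For every prime $p$ there is a constant $C_p$ such that, for all large $s$, some lattice simplex $\Delta$ of degree at most $s$ has $G_\Delta$ a nontrivial elementary abelian $p$-group and
\[
 m(\Delta)\ge\frac{2p}{p-1}\,s-C_p\,s^{2/3}(\log s)^{1/3}.
\]
\end{theorem}
\begin{proof}
All implied constants depend only on $p$. For large $n$ put
\[
 \ell:=\bigl\lceil(n/\log n)^{1/3}\bigr\rceil,\qquad r:=\lceil(\ell+1)\log_pn\rceil,\qquad
 M:=\frac{p-1}{2p}\,n,\qquad T:=\sqrt{nr\log p},
\]
with natural logarithms. Both $T$ and $n/\ell$ are $O(n^{2/3}(\log n)^{1/3})$. Choose $a_1,\ldots,a_n\in\F_p^r$ independently and uniformly. For $g\in\F_p^r$ let $b(g)\in[0,1)^n$ have coordinates $\{\langle a_i,g\rangle/p\}$, and let $|b(g)|$ be their sum.

\emph{Choosing the code.} For fixed $g\ne0$ the coordinates of $b(g)$ are independent and uniform on $\{0,\frac1p,\ldots,\frac{p-1}p\}$. By Hoeffding's inequality~\cite{Hoef}, the probability that $|b(g)|$ differs from $M$ by more than $T$ is at most $2\exp(-2T^2/n)=2p^{-2r}$. There are at most $n^\ell$ nonempty sets $I\subseteq[n]$ with $|I|\le\ell$, and each has $\sum_{i\in I}a_i=0$ with probability $p^{-r}\le n^{-\ell-1}$. Since $2p^{-r}+1/n<1$, we can fix the $a_i$ so that
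\begin{equation}\label{eq-code}
 M-T\le|b(g)|\le M+T\quad(g\ne0),\qquad\sum_{i\in I}a_i\ne0\quad(1\le|I|\le\ell).
\end{equation}
Let $\Delta$ be $\Sigma_n$ in the lattice $\Lambda:=\Z^n+\{b(g):g\in\F_p^r\}$.

\emph{The group.} A point of $\Lambda$ with nonnegative coordinates and fractional part $b(g)$, $g\ne0$, has coordinate sum at least $M-T>1$. So the only lattice points of $\Delta$ are its vertices, and $G_\Delta=\Lambda/\Z^n\cong\F_p^r$.

\emph{The spatial dimension.} A set $I$ is zero-sum exactly when $\sum_{i\in I}a_i=0$. By~\eqref{eq-code} it then has more than $\ell$ elements. Lemma~\ref{lem-simplex}(1) gives $m(\Delta)\ge n-n/\ell$.

\emph{The degree.} Let $y\in\Lambda$ be interior to $t\Delta$. Each $y_i$ is positive, so $y_i\ge1-\{-y_i\}$. The vector $(\{-y_i\})_i$ equals $b(g)$ for some $g$, possibly zero. Hence $t>\sum_iy_i\ge n-M-T$, and $\deg\Delta<M+T+1$.

Given $s$, take $n=\lfloor\frac{2p}{p-1}s-C's^{2/3}(\log s)^{1/3}\rfloor$, with $C'$ so large that $M+T+1\le s$ for all large $s$. Then $\deg\Delta\le s$, and $n-n/\ell$ has the stated size.
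\end{proof}

\section{The optimal general bound}\label{sec-optimal}
This section proves result~(C). By~\eqref{eq-defect}, the ratio four can be approached only through characters of order two. We show that many such characters either contain many disjoint zero-sum sets or can be biased simultaneously.

\begin{lemma}[Zero-sum sets or a bias]\label{lem-bias}
Let $\psi_1,\ldots,\psi_N$ be characters of order two of a finite abelian group $G$, with repetitions allowed and $N\ge64$. At least one of the following holds:
\begin{enumerate}
\item there are at least $N^{2/3}/32$ pairwise disjoint nonempty sets $I\subseteq[N]$ with $\prod_{i\in I}\psi_i=1$;
\item for all signs $\eps_1,\ldots,\eps_N\in\{\pm1\}$, some $g\in G$ has $\sum_i\eps_i\psi_i(g)\ge N^{2/3}/4$.
\end{enumerate}
\end{lemma}
\par\medskip\noindent\emph{Idea of the proof.} If short zero-sum sets are scarce, then most of the characters behave like independent signs when tested against polynomials of low degree. We split them into $\ell\approx N^{1/3}$ blocks, and use a nonnegative weight that shifts the sum in each block by one standard deviation.

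\begin{proof}
Put $\ell:=\lfloor N^{1/3}\rfloor$, so that $\frac34N^{1/3}\le\ell\le N/8$. Repeatedly remove from $[N]$ a nonempty set of at most $4\ell$ indices whose characters have trivial product, as long as one exists. If at least $N/8$ indices are removed, then there were at least $N/(32\ell)\ge N^{2/3}/32$ sets, and~(1) holds.

Otherwise more than $7N/8$ indices remain. Among them choose disjoint blocks $B_1,\ldots,B_\ell$ of size $b:=\lceil3N/(4\ell)\rceil$; this is possible because $\ell b\le3N/4+\ell\le7N/8$. Put
\[
 X_i:=\eps_i\psi_i,\qquad Y_h:=b^{-1/2}\sum_{i\in B_h}X_i,\qquad w:=\prod_{h=1}^\ell\frac{(1+Y_h)^2}2\ \ge0 .
\]
Since $X_i^2=1$, the $h$th factor equals $1+Y_h+b^{-1}\sum X_iX_{i'}$, the sum being over the pairs $i<i'$ in $B_h$. Therefore
\[
 w=\sum_Ic_I\prod_{i\in I}X_i,
\]
where $I$ runs over the subsets of $\bigcup_hB_h$ with at most two elements in each block. Here $c_\varnothing=1$, $c_I=b^{-1/2}$ for singletons, and $0<c_I\le b^{-1/2}$ for every nonempty $I$.

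The symmetric difference of two such sets has at most $4\ell$ elements, none of them removed. So the characters $\prod_{i\in I}\psi_i$ are pairwise distinct. By orthogonality, $\E w=1$, and $\E(wX_i)=b^{-1/2}$ for the $\ell b$ indices $i$ in the blocks. For any other $i$, the nontrivial character $\psi_i$ equals at most one of these products, and not the empty one, so $\E(wX_i)\ge-b^{-1/2}$. Using $3N/4\le\ell b\le N$, we obtain
\[
 \E\Bigl(w\sum_{i=1}^NX_i\Bigr)\ge\frac{2\ell b-N}{\sqrt b}\ge\frac{\sqrt{N\ell}}2\ge\frac{N^{2/3}}4 .
\]
Because $w\ge0$ has mean one, some $g$ satisfies~(2).
\end{proof}

\begin{theorem}[The optimal bound]\label{thm-optimal}
If $m=m(P)\ge128$, then
\begin{equation}\label{eq-second}
 m+\tfrac1{60}\,m^{2/3}\le4\bigl(d-\mu(P)\bigr)\le4\deg P .
\end{equation}
Consequently there is an absolute constant $C$ such that, for all large $s$,
\[
 4s-C\,s^{2/3}(\log s)^{1/3}\le f(s)\le4s-\tfrac1{60}\,s^{2/3}.
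\]
\end{theorem}
\begin{proof}
Let $\Delta$, $k$ and $n$ be as in the proof of Theorem~\ref{thm-prime}, and put $\delta:=d-\mu(P)$. Let $N$ be the number of indices with $q_i=2$, and $N'$ the number with $q_i\ge3$. By~\eqref{eq-m} and~\eqref{eq-defect},
\begin{equation}\label{eq-plain}
 m\le k+N+N',\qquad4\delta\ge2k+N+\tfrac43N'.
\end{equation}
If $N<m/2$, then $k+N'>m/2$, and so $4\delta-m\ge k+N'/3>m/6$. This proves~\eqref{eq-second} in that case. Suppose now that $N\ge m/2\ge64$, and apply Lemma~\ref{lem-bias} to the $N$ characters of order two.

\emph{Many zero-sum sets.} In case~(1), these sets are disjoint from the zero-sum singletons. By Lemma~\ref{lem-simplex}(1), the first inequality in~\eqref{eq-plain} improves to $m\le k+N+N'-N^{2/3}/32$. Hence $4\delta-m\ge N^{2/3}/32$.

\emph{A bias.} In case~(2), fix $\theta\in\R^n$. If $q_i=2$, then $\{x_i(\theta+g)\}$ takes one value below $\frac12$ and one value in $[\frac12,1)$, according to the sign $\chi_i(g)$. Let $\eps_i$ be the sign giving the smaller value, so that
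\[
 \{x_i(\theta+g)\}\le\tfrac34-\tfrac14\eps_i\chi_i(g)\qquad(g\in G).
\]
Choose $g_0$ with $\sum_{q_i=2}\eps_i\chi_i(g_0)\ge N^{2/3}/4$, and average over the coset $g_0+2G$. The characters of order two are constant on this coset. A character of order at least three is nontrivial on $2G$, so by Lemma~\ref{lem-simplex}(3) its coordinate has mean less than $\frac34$. Hence some $g$ in the coset satisfies
\[
 \sum_{i=1}^n\{x_i(\theta+g)\}\le n-\tfrac14(N+N')-\tfrac1{16}N^{2/3}.
\]
By Lemma~\ref{lem-simplex}(2), the right side bounds $\mu(\Delta)$. Then~\eqref{eq-reduce} gives $4\delta\ge2k+N+N'+N^{2/3}/4$, and so $4\delta-m\ge N^{2/3}/4$.

In both cases $4\delta-m\ge(m/2)^{2/3}/32\ge m^{2/3}/60$, which proves~\eqref{eq-second}.

Finally, let $\deg P\le s$ with $s\ge128$. If $m(P)\ge s$, then~\eqref{eq-second} gives $m(P)\le4s-s^{2/3}/60$; if $m(P)<s$, this is trivial. The lower bound on $f(s)$ is Theorem~\ref{thm-lower} with $p=2$.
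\end{proof}

\section{Covering radius, volume and computation}\label{sec-consequences}
This section proves result~(D), and records what remains open.

\subsection{The covering radius}
Codenotti, Santos and Schymura~\cite{CSS} conjectured the first case of the next corollary, and showed that it is equivalent to a conjecture of Gonz\'alez Merino and Schymura~\cite{GMS} on covering minima. The value $d/2$ is attained by $\conv\{\mathbf e_1,\ldots,\mathbf e_d,-\sum_i\mathbf e_i\}$; see~\cite{GMS}.

\begin{corollary}[Covering radius]\label{cor-cover}
If $P$ has an interior lattice point, or if $P$ is spanning and not a Cayley polytope, then $\mu(P)\le d/2$. Every lattice polytope that is not a Cayley polytope has $\mu(P)\le3d/4$.
\end{corollary}
\begin{proof}
Suppose that $P$ has an interior lattice point, and apply Proposition~\ref{prop-reduce} with $A=P\cap\Z^d$. The image of that point is interior to $\Delta$ and is also a vertex of $\Delta$. So $\Delta$ is a point, $k=d$, and~\eqref{eq-reduce} gives $\mu(P)\le d/2$. The other two assertions are Theorem~\ref{thm-prime} with $m(P)=d$.
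\end{proof}

\subsection{Volume}
Let $\Vol(P):=d!\vol(P)$ be the normalized volume. The leading coefficient $h^*_s$ of the $h^*$-polynomial is the number of interior lattice points of $(\codeg P)P$. Batyrev~\cite{Bat} conjectured that $\Vol(P)$ is bounded in terms of $s$ and $h^*_s$, and this was proved in~\cite{HNP} by means of the quadratic bound on $m(P)$. The linear bound gives the correct order of growth in $s$.

\begin{corollary}[Volume versus leading coefficient]\label{cor-volume}
Every lattice polytope of degree $s\ge1$ satisfies
\[
 \Vol(P)\le(4s)!\,(32s)^{4s}\,15^{\,4s\cdot2^{8s+1}}\,h^*_s .
\]
Hence the supremum of $\Vol(P)/h^*_s$ over the polytopes of degree $s$ is $2^{2^{\Theta(s)}}$.
\end{corollary}
\begin{proof}
Write $P$ as the disjunctive hull of $P_0,\ldots,P_n\subseteq\R^m$ with $1\le m\le4s$. For $\lambda\ge0$, the volume $\vol(\sum_i\lambda_iP_i)=\sum_{|\alpha|=m}c_\alpha\lambda^\alpha$ is a polynomial with nonnegative coefficients. Integrating it over the simplex $\sum_i\lambda_i=1$ gives
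\[
 \Vol(P)=\sum_\alpha\alpha_0!\cdots\alpha_n!\,c_\alpha\le m!\,\vol(P_0+\cdots+P_n).
\]
An interior lattice point of $(\codeg P)P$ lies in a fiber $W=\sum_i\lambda_iP_i$ with integers $\lambda_i\ge1$. The interior points of $W$ are interior to $(\codeg P)P$, so $W$ has between $1$ and $h^*_s$ interior lattice points. Pikhurko~\cite{Pik} proved that a lattice $m$-polytope with $j\ge1$ interior lattice points has volume at most $(8m)^m15^{m2^{2m+1}}j$. Since $W$ contains a translate of $P_0+\cdots+P_n$, the bound follows.

For the lower bound, Zaks, Perles and Wills~\cite{ZPW} constructed $s$-dimensional lattice simplices with exactly one interior lattice point and volume $2^{2^{\Omega(s)}}$. These have degree $s$ and $h^*_s=1$.
\end{proof}

\subsection{Computing a disjunctive description}
Deciding whether a lattice simplex has width one is NP-complete~\cite{Sebo}, so computing $m(P)$ exactly is NP-hard. Our reduction approximates it using only linear algebra.

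\begin{corollary}[Approximation]\label{cor-algorithm}
Given a finite set $A\subseteq\Z^d$ whose convex hull $P$ has dimension $d$, one can compute in polynomial time a disjunctive description of $P$ whose spatial dimension $\widehat m$ satisfies
\[
 \tfrac14\widehat m\le d-\mu(P)\le\deg P\le m(P)\le\widehat m .
\]
If the differences of points of $A$ generate $\Z^d$, then $\frac14$ can be replaced by $\frac12$.
\end{corollary}
\begin{proof}
Carry out the proof of Proposition~\ref{prop-reduce}, storing the kernel of the current projection. There are at most $d$ steps. The kernel is always spanned by differences of points of $A$, so each step is rational linear algebra of polynomial size. At the end, pull the coordinates $x_1,\ldots,x_n$ of $\Delta$ back to affine functions on $\R^d$, and output those with integer coefficients. These are exactly the ones with $q_i=1$, so they form a description with $\widehat m=k+n_1$. Inequality~\eqref{eq-defect} holds for every choice of $A$, and it gives $d-\mu(P)\ge k/2+n_1/4$. If $G_A$ is trivial, then $n_1=0$.
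\end{proof}

\begin{remark}[What remains open]
Our bounds on $4s-f(s)$ differ by a factor $(\log s)^{1/3}$. We also do not know whether $\mu(P)\le d/2$ for every lattice polytope that is not a Cayley polytope; the proof of Lemma~\ref{lem-zsf} uses symmetry under negation, which is available only for half-integral translates.
\end{remark}

\end{document}
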